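\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\smallskip\noindent{\bf Proof}:}{\hfill\rule{2mm}{3mm}\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\bd}{\partial\Omega}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{On the Prandtl--Batchelor theorem for steady 2D incompressible flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{LNP}, Lopes Filho, Nussenzveig Lopes and Planas bounded the vorticity of planar flows with Navier friction by a maximum principle whose boundary term can be absorbed. We apply this idea to steady flows, first at the wall and then along closed streamlines. For Navier friction, in any smooth bounded simply connected domain and for wall forcing of any size, we prove the Prandtl--Batchelor theorem with no hypothesis on the solutions. Every sequence of steady flows with viscosity $\nu\to0$ has a subsequence converging to an Euler flow with constant vorticity in each eddy, and the viscous vorticity inside an eddy is within $O(e^{-c/\sqrt\nu})$ of a constant. We also construct the flows with a single eddy and compute their vorticity. For the no-slip condition we prove the theorem assuming only that the stream functions do not change sign.
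\end{abstract}

\section{Introduction}

In \cite{LNP}, M.C. Lopes Filho, H.J. Nussenzveig Lopes and G. Planas obtained a viscosity-independent bound for the vorticity of time-dependent planar flow under the Navier friction condition. Their argument has two steps. A maximum principle reduces the estimate to the values of vorticity on the boundary. These values are then bounded by a small fraction of the quantity being estimated, plus a term controlled by the energy. We use the same two steps on a different problem, the inviscid limit of steady flows with closed streamlines.

A steady flow has no initial data with which to choose among the infinitely many stationary solutions of the Euler equations. L. Prandtl \cite{prandtl} and G.K. Batchelor \cite{batchelor} argued that viscosity makes the choice: at high Reynolds number the vorticity should be constant in each eddy. The value of the constant was discussed in \cite{batchelor,FL,wood}. The classical derivation takes for granted that the viscous flows converge together with their derivatives, that the limit is smooth, and that the streamlines are nested. None of this is known in advance, since boundary layers may separate and enter the interior. The problem is to obtain the conclusion from the equations and the boundary conditions alone.

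The rigorous work known to us is of two kinds. The first constructs particular solutions in perturbative regimes. This was done for the boundary layer equations by S.-C. Kim \cite{kim} and by Drivas, Iyer and Nguyen \cite{DIN}. It was done for the Navier--Stokes equations by Fei, Gao, Lin and Tao \cite{FGLT,FGLT2}, in a disk or an annulus with nearly constant wall velocity. For Navier friction, the steady inviscid limit in a periodic channel is studied in \cite{CWW}. The second kind identifies the limit once convergence is granted. Gui, Xie and Xu \cite{GXX} dispense with nested streamlines, but they assume that the viscous flows converge to a classical Euler solution. We know of no earlier result that proves compactness and identifies the limit for large data.

We settle the problem for the Navier friction condition, in an arbitrary smooth bounded simply connected domain. Theorem \ref{thmA} shows that every sequence of steady flows with vanishing viscosity has a uniformly convergent subsequence, and that the limit is an Euler flow with bounded vorticity, constant in each eddy. It also shows that, at viscosity $\nu$, the oscillation of vorticity inside an eddy is at most $Ce^{-c/\sqrt\nu}$. Theorem \ref{thmB} gives a necessary and sufficient condition for a single eddy filling the domain to be such a limit, and a formula for its vorticity.

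For the no-slip condition our answer is partial. Theorem \ref{thmC} proves the Prandtl--Batchelor theorem when the viscous stream functions do not change sign. This is weaker than the hypothesis of nested streamlines, and neither bounds nor convergence are assumed. When there are counter-rotating eddies we need a uniform $L^4$ bound on velocity, which we do not prove.

Several ingredients are borrowed. Lemma \ref{navierbound} is the steady form of the estimate in \cite{LNP}. Novikov, Papanicolaou and Ryzhik \cite{NPR} combined the maximum principle with estimates along streamlines for a passive scalar in a given smooth cellular flow. We adapt their device to a flow which is itself unknown, and of whose streamlines we know nothing. We also use Lebesgue's oscillation lemma, which is familiar in steady plane flow from \cite{GW}, and an integration by parts of the kind used for the thin film equation \cite{DGG}.

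Section 2 sets up the problem, and Section 3 contains the {\it a priori} estimates. In Section 4, the core of the article, we prove that vorticity becomes constant inside an eddy. In Section 5 we construct viscous flows close to a single eddy. In Section 6 we pass to the limit and state what remains open.

\section{Preliminaries}

Let $\Omega\subset\R^2$ be a bounded simply connected domain with smooth boundary. We write $\n$ for the outward unit normal, $\tau=\n^\perp$ for the counterclockwise unit tangent and $\kappa$ for the curvature of $\bd$. For $0<\nu\le1$ we consider the steady Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
u\cdot\nabla u=-\nabla p+\nu\Delta u,\quad \dv u=0 & \mbox{ in }\Omega,\\
u\cdot\n=0 & \mbox{ on }\bd.
\end{array}\right.
\end{equation}
The flow is driven from the wall, either through the Navier friction condition
\begin{equation}\label{navier}
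2(Du)_S\,\n\cdot\tau+\alpha\,u\cdot\tau=f\quad\mbox{ on }\bd,
\end{equation}
or through the no-slip condition
\begin{equation}\label{noslip}
u\cdot\tau=U\quad\mbox{ on }\bd.
\end{equation}
Here $(Du)_S$ is the symmetric part of $Du$. The functions $\alpha$, $f$ and $U$ are smooth and independent of $\nu$, with $\alpha\ge0$ and $\alpha\not\equiv0$. A wall sliding with velocity $U\tau$ corresponds to $f=\alpha U$ in (\ref{navier}).

By a solution we mean one which is smooth in $\overline\Omega$. Classical theory provides solutions of both problems for every $\nu$. They need not be unique, and our estimates apply to all of them. Norms with no indicated domain are taken over $\Omega$. For the standard maximum principles, elliptic estimates and fixed point theorem used below, see \cite{GT}.

We write $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ with $\psi=0$ on $\bd$, so that $u\cdot\tau=\partial_\n\psi$. The vorticity $\omega=\curl u=\Delta\psi$ satisfies
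\begin{equation}\label{vort}
u\cdot\nabla\omega=\nu\Delta\omega .
\end{equation}
Let $g$ be a $C^1$ function with $g(0)=0$, and multiply (\ref{vort}) by $g(\psi)$. The convective term integrates to zero. Hence
\begin{equation}\label{flux}
\int_\Omega h(\psi)\,\nabla\psi\cdot\nabla\omega\,dx=0\qquad\mbox{for every continuous } h .
\end{equation}
This is an integrated form of the circulation condition in \cite{batchelor}.

The following identity is taken from \cite{CMR}.

\begin{lemma}\label{bdry}
If $v$ is a smooth vector field tangent to $\bd$, then
\[\curl v=2(Dv)_S\,\n\cdot\tau+2\kappa\,v\cdot\tau\quad\mbox{ on }\bd.\]
\end{lemma}

Set $\beta=2\kappa-\alpha$. By Lemma \ref{bdry}, condition (\ref{navier}) is equivalent to
\begin{equation}\label{navierv}
\omega=f+\beta\,\partial_\n\psi\quad\mbox{ on }\bd.
\end{equation}
Let $v$ be smooth, divergence free and tangent to $\bd$. Then $\Delta v=2\dv(Dv)_S=\nabla^\perp\curl v$. Integrating $v\cdot\Delta v$ by parts in these two ways and using Lemma \ref{bdry}, we find
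\begin{equation}\label{form}
\begin{split}
{\cal E}(v)&\equiv2\int_\Omega|(Dv)_S|^2dx+\int_{\bd}\alpha(v\cdot\tau)^2dS\\
&=\int_\Omega(\curl v)^2dx-\int_{\bd}\beta(v\cdot\tau)^2dS .
\end{split}
\end{equation}
A rigid motion which vanishes on an arc is zero. Korn's inequality and the usual compactness argument therefore give
\begin{equation}\label{korn}
\|v\|_{H^1}^2\le C\,{\cal E}(v).
\end{equation}

We now describe the flows predicted by Prandtl and Batchelor. Recall that functions in $W^{1,4}_0(\Omega)$ are continuous.

\begin{definition}\label{PB}
The eddies of $\psi\in W^{1,4}_0(\Omega)$ are the connected components of $\{\psi\ne0\}$. We call $u=\nabla^\perp\psi$ a Prandtl--Batchelor flow if:
\begin{enumerate}
\item[(i)] $\int_\Omega u\cdot(u\cdot\nabla)\varphi\,dx=0$ for every divergence free $\varphi\in C^\infty_c(\Omega)$;
\item[(ii)] each eddy is simply connected, and $\Delta\psi$ is constant in it.
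\end{enumerate}
\end{definition}

Outside the eddies $u$ vanishes almost everywhere. The simplest examples are the multiples of $\nabla^\perp\phi$, where
\[\Delta\phi=1\ \mbox{ in }\Omega,\qquad \phi=0\ \mbox{ on }\bd.\]
Put $q=\partial_\n\phi$. Then $\phi<0$ in $\Omega$, $q>0$ on $\bd$, and $\int_{\bd}q\,dS=|\Omega|$. Define
\begin{equation}\label{star}
\omega_*=\frac{\int_{\bd}fq\,dS}{|\Omega|-\int_{\bd}\beta q^2dS}.
\end{equation}
The denominator equals ${\cal E}(\nabla^\perp\phi)$, so it is positive.

\section{{\it A priori} estimates}

We begin with the friction condition.

\begin{lemma}\label{navierbound}
There is a constant $C$, depending only on $\Omega$ and $\alpha$, such that every solution of (\ref{NS}), (\ref{navier}) satisfies
\[\|u\|_{W^{1,4}}+\|\omega\|_{L^\infty}\le C\|f\|_{L^\infty(\bd)}.\]
\end{lemma}

\begin{proof}
Write $F=\|f\|_{L^\infty(\bd)}$. Taking $h=1$ in (\ref{flux}) and using (\ref{navierv}), we get
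\begin{equation}\label{energy}
\int_\Omega\omega^2dx=\int_{\bd}(f+\beta\,u\cdot\tau)\,u\cdot\tau\,dS .
\end{equation}
By (\ref{form}) this says that ${\cal E}(u)=\int_{\bd}f\,u\cdot\tau\,dS$. Thus (\ref{korn}) and the trace theorem give $\|u\|_{H^1}\le CF$.

The maximum principle for (\ref{vort}), together with (\ref{navierv}), gives
\[\|\omega\|_{L^\infty}\le F+C\|u\|_{L^\infty}.\]
Elliptic regularity gives $\|u\|_{W^{1,4}}\le C\|\omega\|_{L^\infty}$. By interpolation,
\[\|u\|_{L^\infty}\le C\|u\|_{L^2}^{1/3}\|u\|_{W^{1,4}}^{2/3}\le CF^{1/3}\|\omega\|_{L^\infty}^{2/3}.\]
Young's inequality allows us to absorb the last factor, and the result follows.
\end{proof}

Under the no-slip condition we have no such control of the boundary vorticity. There is, however, an identity in which only the boundary velocity appears.

\begin{lemma}\label{noslipbound}
Let $u$ be a solution of (\ref{NS}), (\ref{noslip}) whose stream function does not change sign. Then, for every $s>0$,
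\begin{equation}\label{layer}
\int_{\{|\psi|<s\}}|u|^4dx\le s\int_{\bd}|U|^3dS .
\end{equation}
In particular $\|u\|_{L^4}\le C\|U\|_{L^3(\bd)}$, where $C$ depends only on $\Omega$.
\end{lemma}

\begin{proof}
Since $|u|=|\nabla\psi|$ and $\omega=\Delta\psi$, we have the pointwise identities
\begin{gather*}
\dv\big(\nabla|u|^2+\omega\nabla\psi\big)=3\nabla\psi\cdot\nabla\omega+2|D^2\psi|^2+\omega^2,\\
\nabla\psi\cdot\big(\nabla|u|^2+\omega\nabla\psi\big)=\dv\big(|u|^2\nabla\psi\big).
\end{gather*}
Let $h$ be a $C^{1,1}$ function with $h(0)=0$. We multiply the first identity by $h(\psi)$, use (\ref{flux}), and integrate by parts twice with the help of the second identity:
\begin{equation}\label{cubic}
\begin{split}
\int_\Omega h(\psi)\big(2|D^2\psi|^2+\omega^2\big)dx&=-\int_\Omega h'(\psi)\dv\big(|u|^2\nabla\psi\big)dx\\
&=\int_\Omega h''(\psi)|u|^4dx-h'(0)\int_{\bd}U^3dS .
\end{split}
\end{equation}
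Suppose that $\psi\ge0$. Choose $h(t)=t-t^2/(2s)$ for $t\le s$ and $h(t)=s/2$ for $t\ge s$. The left side of (\ref{cubic}) is then nonnegative, and (\ref{layer}) follows. If $\psi\le0$ we use $h(-t)$ instead.

Finally, let $s$ decrease to $\|\psi\|_{L^\infty}$ in (\ref{layer}), and use the Sobolev inequality $\|\psi\|_{L^\infty}\le C\|u\|_{L^4}$.
\end{proof}

{\bf Remark:} Viscosity does not appear in (\ref{flux}). This is the reason why both estimates are uniform in $\nu$.

\section{Homogenization of vorticity inside an eddy}

No condition on the tangential velocity is used in this section. For $s>0$ we write
\[A_s=\{x\in\Omega:|\psi(x)|>s\}.\]
An {\it invariant cutoff} is a Lipschitz function $\eta$, compactly supported in $\Omega$, with $u\cdot\nabla\eta=0$. If $\chi$ is Lipschitz and vanishes on $[0,s]$, then $\chi(|\psi|)$ is an invariant cutoff. So is its product with the indicator function of a component of $A_s$.

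The first lemma concerns the linear equation, because we will need it again in Section 5.

\begin{lemma}\label{linear}
Let $\psi\in C^1(\overline\Omega)$ vanish on $\bd$, let $u=\nabla^\perp\psi$, and let $\theta\in C^2(\Omega)$ satisfy $u\cdot\nabla\theta=\nu\Delta\theta$. Then:
\begin{enumerate}
\item[(a)] If $\gamma\subset\Omega$ is a Jordan curve, the values of $\theta$ inside $\gamma$ lie between $\min_\gamma\theta$ and $\max_\gamma\theta$.
\item[(b)] For every invariant cutoff $\eta$ and every constant $m$,
\[\|\eta\nabla\theta\|_{L^2}\le2\|(\theta-m)\nabla\eta\|_{L^2}.\]
\item[(c)] For concentric disks $B_r\subset B_\rho\subset\Omega$,
\[\Big(\osc_{B_r}\theta\Big)^2\log\frac\rho r\le2\pi\int_{B_\rho}|\nabla\theta|^2dx .\]
\end{enumerate}
\end{lemma}

\begin{proof}
The region enclosed by $\gamma$ lies in $\Omega$, because $\Omega$ is simply connected. So (a) is the maximum principle.

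For (b), multiply the equation by $\eta^2(\theta-m)$. The convective term integrates to zero, which leaves
\[\int_\Omega\eta^2|\nabla\theta|^2dx=-2\int_\Omega\eta(\theta-m)\nabla\eta\cdot\nabla\theta\,dx .\]
We conclude by the Cauchy--Schwarz inequality.

For (c), let $r<t<\rho$. By (a),
\[\Big(\osc_{B_r}\theta\Big)^2\le\Big(\int_{\partial B_t}|\nabla\theta|\,dS\Big)^2\le2\pi t\int_{\partial B_t}|\nabla\theta|^2dS .\]
Divide by $t$ and integrate from $r$ to $\rho$.
\end{proof}

For the rest of the section, $u$ is a solution of (\ref{NS}) with
\begin{equation}\label{M}
\|u\|_{L^4}\le M .
\end{equation}
The constants $C,c>0$ depend only on $\Omega$, $M$ and the level $s$ under consideration. We extend $\psi$ by zero. By Morrey's inequality $\psi$ is bounded in $C^{1/2}(\R^2)$, so there is $\rho=\rho(s,M)>0$ such that
\begin{equation}\label{rho}
B(x,\rho)\subset A_{s/2}\qquad\mbox{for all }x\in A_s .
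\end{equation}

\begin{lemma}\label{interior}
For every $s>0$ we have $|u|+|\omega|\le C$ in $A_s$.
\end{lemma}

\begin{proof}
We prove a chain of bounds. Each holds for every $s>0$, so it may be used at level $s/2$ in the next step.

Let $\eta=\chi(|\psi|)$, where $\chi$ equals $0$ on $[0,s/2]$, equals $1$ on $[s,\infty)$, and is linear in between. Then $|\nabla\eta|\le2|u|/s$. Take $h(\psi)=\eta^2$ in (\ref{flux}) and integrate by parts:
\[\int_\Omega\eta^2\omega^2dx=-2\int_\Omega\eta\,\omega\,\nabla\eta\cdot\nabla\psi\,dx\le\frac4s\|\eta\omega\|_{L^2}M^2 .\]
Thus $\|\omega\|_{L^2(A_s)}\le C$.

By (\ref{rho}) and interior regularity for $\Delta\psi=\omega$, the function $\psi$ is bounded in $H^2(B(x,\rho/2))$ for each $x\in A_s$. A bounded number of these disks cover $A_s$. Hence $\|u\|_{L^8(A_s)}\le C$.

Next let $X=\|\nabla(\eta^2\omega)\|_{L^2}$. We use Lemma \ref{linear}(b) with the cutoff $\eta^2$, followed by the H\"older and Sobolev inequalities:
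\begin{align*}
X&\le3\|\omega\nabla(\eta^2)\|_{L^2}\le C\|\eta\,\omega\,u\|_{L^2}\\
&\le C\|u\|_{L^8(A_{s/2})}\,\|\eta^2\omega\|_{L^4}^{1/2}\,\|\omega\|_{L^2(A_{s/2})}^{1/2}\le CX^{1/2}.
\end{align*}
Therefore $\|\nabla\omega\|_{L^2(A_s)}\le C$.

For $x\in A_s$, Lemma \ref{linear}(c) now bounds the oscillation of $\omega$ in $B(x,\rho/2)$. Since the $L^2$ norm of $\omega$ in this disk is also bounded, we get $|\omega(x)|\le C$. The interior gradient estimate for $\Delta\psi=\omega$ then gives $|u(x)|\le C$.
\end{proof}

We now repeat the two steps of Lemma \ref{navierbound}, with a closed streamline in place of the wall. The oscillation of $\omega$ on the streamline controls its oscillation inside, and it is itself a small fraction of the oscillation in a slightly larger region.

\begin{lemma}\label{step}
Let $a,d>0$ and $b=a+3d$. Suppose that $|u|\le K$ and $|\nabla u|\le L$ in $A_a$, and let $S=|A_a\setminus A_b|$. If $E\subset E'$ are connected components of $A_b$ and $A_a$ respectively, then
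\[\osc_E\omega\le\frac{4KS}{d^2}\Big(\nu L+\frac{\nu^2K^2}{d^2}\Big)^{1/2}\osc_{E'}\omega .\]
\end{lemma}

\begin{proof}
For $j=1,2$, let $\chi_j$ equal $0$ below $a+(j-1)d$, equal $1$ above $a+jd$, and be linear in between. Set $\eta_j=\chi_j(|\psi|)$ in $E'$ and $\eta_j=0$ elsewhere. These are invariant cutoffs. Their gradients are bounded by $K/d$ and vanish almost everywhere outside $E'\setminus A_b$.

Apply Lemma \ref{linear}(b) to $\eta_1$, taking for $m$ any value of $\omega$ in $E'$. With $G=E'\cap A_{a+d}$ we obtain
\begin{equation}\label{s1}
\|\nabla\omega\|_{L^2(G)}\le\frac{2KS^{1/2}}{d}\osc_{E'}\omega .
\end{equation}

Let $w=u\cdot\nabla\omega=\nu\Delta\omega$. Then
\[\int_\Omega\eta_2^2w^2dx=-\nu\int_\Omega\eta_2^2\,\nabla w\cdot\nabla\omega\,dx-2\nu\int_\Omega\eta_2\,w\,\nabla\eta_2\cdot\nabla\omega\,dx .\]
Moreover,
\[\nabla w\cdot\nabla\omega=\sum_{i,j}\partial_iu_j\,\partial_i\omega\,\partial_j\omega+\frac12\,u\cdot\nabla|\nabla\omega|^2,\]
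and the last term integrates to zero against $\eta_2^2$. Since $\eta_2$ vanishes outside $G$, Young's inequality gives
\begin{equation}\label{s2}
\|\eta_2w\|_{L^2}^2\le\Big(2\nu L+\frac{4\nu^2K^2}{d^2}\Big)\|\nabla\omega\|_{L^2(G)}^2 .
\end{equation}

By Sard's theorem, almost every $t\in(a+2d,b)$ is a regular value of $|\psi|$. For such $t$, the component of $A_t$ containing $E$ is a smooth domain whose closure lies in $E'$. Its outer boundary is a Jordan curve $\gamma$ which encloses $E$ and has unit tangent $\pm u/|u|$. Lemma \ref{linear}(a) gives
\[\osc_E\omega\le\osc_\gamma\omega\le\int_\gamma\frac{|w|}{|u|}\,dS\le\int_{E'\cap\{|\psi|=t\}}\frac{|w|}{|\nabla\psi|}\,dS .\]
We integrate in $t$ and use the coarea formula:
\[d\,\osc_E\omega\le\int_{E'\cap\{a+2d<|\psi|<b\}}|w|\,dx\le S^{1/2}\|\eta_2w\|_{L^2}.\]
The result follows from (\ref{s1}) and (\ref{s2}).
\end{proof}

Iterating this estimate gives the main result of the section.

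\begin{Prop}\label{homog}
Let $s>0$ and $M>0$. There exist $C,c>0$, depending only on $s$, $M$ and $\Omega$, with the following property. If $0<\nu\le1$ and $u$ is a solution of (\ref{NS}) satisfying (\ref{M}), then
\[\osc_E\omega\le Ce^{-c/\sqrt\nu}\]
for every connected component $E$ of $\{|\psi|>s\}$.
\end{Prop}

\begin{proof}
We first show that, if $|\nabla u|\le L$ in $A_{s/2}$ for some $L\ge1$, then
\begin{equation}\label{iter}
\osc_E\omega\le C\exp\big(-c/\sqrt{\nu L}\big)\qquad\mbox{for every component }E\mbox{ of }A_s .
\end{equation}
Let $N\ge1$ be an integer, and let $a_j=(1+j/N)s/2$ for $0\le j\le N$. Denote by $E_j$ the component of $A_{a_j}$ containing $E$, so that $E=E_N\subset\dots\subset E_0$.

The sets $A_{a_j}\setminus A_{a_{j+1}}$, $0\le j<N$, are disjoint. At least $N/2$ of them therefore have measure at most $2|\Omega|/N$. For these $j$ we apply Lemma \ref{step} with $d=s/(6N)$, taking $K$ from Lemma \ref{interior}:
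\[\osc_{E_{j+1}}\omega\le C_0\big(N\sqrt{\nu L}+\nu N^2\big)\osc_{E_j}\omega .\]
For the other $j$ we use only that $E_{j+1}\subset E_j$. Choose $c\le1$ with $2C_0c\le e^{-2}$, and let $N$ be the integer part of $c/\sqrt{\nu L}$. Then $N\sqrt{\nu L}\le c$ and $\nu N^2\le c$, so the factor above is at most $e^{-2}$. Hence
\[\osc_E\omega\le e^{-N}\osc_{E_0}\omega,\]
which also holds trivially if $N=0$. Together with Lemma \ref{interior}, this proves (\ref{iter}).

Next we estimate $\nabla u$. Let $x\in A_s$ and $B=B(x,\rho)$, as in (\ref{rho}). For $y\in B(x,\rho/2)$, the function $z\mapsto\omega(y+\nu\rho z/2)$ solves, in the unit disk, a drift-diffusion equation with unit diffusivity and drift $\rho u/2$. The drift is bounded, by Lemma \ref{interior}. Interior $W^{2,p}$ estimates therefore give
\[|\nabla\omega(y)|\le C\nu^{-1}\osc_B\omega .\]
By interpolation, the $C^{1/2}$ seminorm of $\omega$ in $B(x,\rho/2)$ is at most $C\nu^{-1/2}\osc_B\omega$. The Schauder estimate for $\Delta\psi=\omega$ then yields
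\begin{equation}\label{lip}
|\nabla u(x)|\le C\Big(1+\nu^{-1/2}\osc_B\omega\Big).
\end{equation}
Note that $B$ lies in a single component of $A_{s/2}$.

Estimates (\ref{iter}) and (\ref{lip}) hold at every level $s$, and we use each of them twice. First, (\ref{lip}) and Lemma \ref{interior} allow us to take $L=C\nu^{-1/2}$. By (\ref{iter}), at every level,
\[\osc_E\omega\le C\exp(-c\nu^{-1/4})\le C\nu^{1/2}.\]
Returning to (\ref{lip}), we may now take $L=C$, and (\ref{iter}) gives the result.
\end{proof}

{\bf Remark 1:} The set $E$ may contain stagnation points, separatrices and any number of smaller gyres. The same constant approximates the vorticity in all of them.

{\bf Remark 2:} The power of $\nu$ is the best possible for the linear equation. For a rigid rotation of the unit disk, $\partial_\vartheta\theta=\nu\Delta\theta$ has the solution $I_1(r\sqrt{i/\nu})\,e^{i\vartheta}$, where $I_1$ is the modified Bessel function. It decays away from the boundary like $\exp(-(1-r)/\sqrt{2\nu})$.

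\section{Viscous flows near a single eddy}

In this section we return to the friction condition and assume that $\omega_*\ne0$. We look for the vorticity as a fixed point near the constant function $\omega_*$.

For $\zeta\in L^4(\Omega)$, let $\psi_\zeta$ solve $\Delta\psi_\zeta=\zeta$ with zero boundary values. The map $\zeta\mapsto\psi_\zeta$ is bounded into $W^{2,4}(\Omega)$, hence compact into $C^1(\overline\Omega)$. The function
\[g_\zeta=f+\beta\,\partial_\n\psi_\zeta\]
is the trace of a $W^{1,4}$ function which depends continuously on $\zeta$. Define $T_\nu\zeta=\theta$ as the $H^1$ solution of
\begin{equation}\label{aux}
\nabla^\perp\psi_\zeta\cdot\nabla\theta=\nu\Delta\theta\ \mbox{ in }\Omega,\qquad\theta=g_\zeta\ \mbox{ on }\bd.
\end{equation}
The drift is bounded and divergence free, so the Lax--Milgram lemma applies. It shows that $T_\nu$ is well defined, continuous from $L^4$ to $H^1$, and bounded on bounded sets. In particular $T_\nu$ is compact in $L^4$. The drift is also H\"older continuous, so $\theta\in C^2(\Omega)$. By the maximum principle,
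\begin{equation}\label{auxmax}
\|\theta\|_{L^\infty}\le\|g_\zeta\|_{L^\infty(\bd)}\le C(1+\|\zeta\|_{L^4}),
\end{equation}
with $C$ independent of $\nu$.

Let ${\cal B}=\{\zeta:\|\zeta-\omega_*\|_{L^4}\le r_0\}$. For $\zeta\in{\cal B}$, the function $\psi_\zeta/\omega_*$ is within $Cr_0$ of $\phi$ in $C^1(\overline\Omega)$. We fix $r_0>0$ so small that, for all $\zeta\in{\cal B}$,
\[\psi_\zeta/\omega_*<0\ \mbox{ in }\Omega,\qquad\partial_\n\psi_\zeta/\omega_*\ge q/2\ \mbox{ on }\bd.\]
Then $\int_\Omega\zeta\,dx=\int_{\bd}\partial_\n\psi_\zeta\,dS$ is bounded away from zero on ${\cal B}$, and we may define
\[\Lambda(\zeta)=\frac{\int_{\bd}g_\zeta\,\partial_\n\psi_\zeta\,dS}{\int_\Omega\zeta\,dx}.\]
This is the average of the boundary data, weighted by the speed at the wall. We identify numbers with constant functions.

\begin{lemma}\label{average}
The quantity $\varepsilon(\nu)=\sup_{\zeta\in{\cal B}}\|T_\nu\zeta-\Lambda(\zeta)\|_{L^4}$ tends to zero as $\nu\to0$.
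\end{lemma}

\begin{proof}
Let $\nu_k\to0$ and $\zeta_k\in{\cal B}$. Write $\psi_k=\psi_{\zeta_k}$ and $\theta_k=T_{\nu_k}\zeta_k$. It is enough to show that $\theta_k-\Lambda(\zeta_k)\to0$ in $L^4$ along a subsequence. We may assume that $\zeta_k\rightharpoonup\zeta\in{\cal B}$. Then $\psi_k\to\psi=\psi_\zeta$ in $C^1(\overline\Omega)$ and $\Lambda(\zeta_k)\to\Lambda(\zeta)$.

By (\ref{auxmax}), the $\theta_k$ are uniformly bounded. Since $\psi$ does not vanish in $\Omega$, Lemma \ref{linear}(b) with cutoffs $\chi(|\psi_k|)$ bounds them in $H^1_{\rm loc}(\Omega)$. By Lemma \ref{linear}(c) they are locally equicontinuous. A subsequence therefore converges locally uniformly, and weakly in $H^1_{\rm loc}$, to a continuous function $\theta$. Passing to the limit in (\ref{aux}), we get $\nabla^\perp\psi\cdot\nabla\theta=0$ almost everywhere.

Let $\pi$ be the nearest point projection onto $\bd$. For small $t_0$, the map $x\mapsto(\pi(x),|\psi(x)|)$ is a $C^1$ diffeomorphism of $\{0<|\psi|<t_0\}$ onto $\bd\times(0,t_0)$. In these coordinates, $\nabla^\perp\psi$ is a nonvanishing field along the first factor. Hence $\theta$ is constant on each of the Jordan curves $\{|\psi|=t\}$, $0<t<t_0$. Applying Lemma \ref{linear}(a) to $\theta_k$, we see that $\theta$ is constant inside each of these curves. Thus $\theta$ equals a constant $m$ in $\Omega$, and $\theta_k\to m$ in $L^4$ by bounded convergence.

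To identify $m$, test (\ref{aux}) with $\psi_k$. The convective term vanishes, so $\int_\Omega\nabla\theta_k\cdot\nabla\psi_k\,dx=0$. That is,
\[\int_\Omega\theta_k\zeta_k\,dx=\int_{\bd}g_{\zeta_k}\,\partial_\n\psi_k\,dS .\]
Letting $k\to\infty$ gives $m=\Lambda(\zeta)$.
\end{proof}

\begin{Prop}\label{exist}
Assume that $\omega_*\ne0$. For every sufficiently small $\nu$ there is a solution $u^\nu$ of (\ref{NS}), (\ref{navier}) such that $\|\omega^\nu-\omega_*\|_{L^4}\to0$ as $\nu\to0$.
\end{Prop}

\begin{proof}
The functional $\Lambda$ is a continuous quadratic polynomial divided by a continuous linear functional, and the latter is bounded away from zero on ${\cal B}$. Hence there is a bounded linear functional $\ell$ on $L^4$ such that
\[|\Lambda(\omega_*+\xi)-\Lambda(\omega_*)-\ell(\xi)|\le C\|\xi\|_{L^4}^2\qquad\mbox{for }\|\xi\|_{L^4}\le r_0 .\]
For a constant $m\in{\cal B}$ we have $\psi_m=m\phi$, so
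\[\Lambda(m)=\frac1{|\Omega|}\Big(\int_{\bd}fq\,dS+m\int_{\bd}\beta q^2dS\Big).\]
In view of (\ref{star}), it follows that $\Lambda(\omega_*)=\omega_*$ and
\[1-\ell(1)={\cal E}(\nabla^\perp\phi)/|\Omega|>0 .\]
Consequently the operator $\xi\mapsto\xi-\ell(\xi)$ has the bounded inverse
\[J\xi=\xi+\frac{\ell(\xi)}{1-\ell(1)}.\]
The function $\omega_*+\xi$ is a fixed point of $T_\nu$ if and only if $\xi$ is a fixed point of
\[\Phi(\xi)=J\big[T_\nu(\omega_*+\xi)-\omega_*-\ell(\xi)\big].\]
The map $\Phi$ is continuous and compact. For $\|\xi\|_{L^4}\le r_0$ it satisfies
\[\|\Phi(\xi)\|_{L^4}\le C_1\big(\varepsilon(\nu)+\|\xi\|_{L^4}^2\big),\]
with $C_1$ independent of $\nu$. Let $r=2C_1\varepsilon(\nu)$. By Lemma \ref{average}, for small $\nu$ we have $r\le r_0$ and $C_1r\le1/2$. Then $\Phi$ maps the closed ball of radius $r$ into itself. Schauder's theorem gives $\omega^\nu=T_\nu\omega^\nu$ with $\|\omega^\nu-\omega_*\|_{L^4}\le r$.

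Put $\psi^\nu=\psi_{\omega^\nu}$ and $u^\nu=\nabla^\perp\psi^\nu$. By (\ref{auxmax}), $\psi^\nu\in W^{2,p}$ for all finite $p$. If $\psi^\nu\in W^{k+1,p}$ with $k\ge1$ and $p>2$, then elliptic regularity for (\ref{aux}) gives $\omega^\nu\in W^{k,p}$, and so $\psi^\nu\in W^{k+2,p}$. Thus $u^\nu$ is smooth in $\overline\Omega$, and it satisfies (\ref{vort}) and (\ref{navierv}). The field $u^\nu\cdot\nabla u^\nu-\nu\Delta u^\nu$ is curl free, hence a gradient. So $u^\nu$ solves (\ref{NS}), (\ref{navier}).
\end{proof}

\section{Inviscid limit and conclusions}

We first record what Proposition \ref{homog} says about limits, for either boundary condition. Note that the stream functions of a sequence bounded in $L^4$ always have a uniformly convergent subsequence.

\begin{lemma}\label{limit}
Let $u^k$ be solutions of (\ref{NS}) with viscosities $\nu_k\to0$, bounded in $L^4$. Suppose that $\psi^k\to\psi$ uniformly, and let $u=\nabla^\perp\psi$. Then $u$ satisfies condition (ii) of Definition \ref{PB}. In each eddy of $\psi$, both $u^k\to u$ and $\omega^k\to\Delta\psi$ locally uniformly.
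\end{lemma}

\begin{proof}
Let $V$ be an eddy, and let $V'$ be a connected open set with compact closure in $V$. There is $s>0$ such that, for large $k$, the set $V'$ lies in one component of $\{|\psi^k|>s\}$. By Proposition \ref{homog}, $\osc_{V'}\omega^k\to0$. Since $\omega^k\to\Delta\psi$ in the sense of distributions, $\Delta\psi$ is constant in $V'$ and the convergence is uniform there. Hence $\Delta\psi$ equals a constant $\omega_V$ in $V$. The interior gradient estimate, applied to $\psi^k-\psi$, gives the convergence of $u^k$.

Suppose, for instance, that $\psi>0$ in $V$. Since $\psi=0$ on $\partial V$, we have $\omega_V<0$. Let $\gamma$ be a Jordan curve in $V$. By Lemma \ref{linear}(a), $\omega^k\to\omega_V$ uniformly in the region enclosed by $\gamma$. So $\psi$ is superharmonic in that region, and therefore positive. The region is thus contained in $V$, which proves that $V$ is simply connected.
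\end{proof}

We can now prove the Prandtl--Batchelor theorem for the friction condition.

\begin{Theorem}\label{thmA}
For $0<\nu\le1$, let $u^\nu$ be any solution of (\ref{NS}), (\ref{navier}). For each $s>0$ there are $C,c>0$, depending only on $s$, $\Omega$, $\alpha$ and $\|f\|_{L^\infty}$, such that
\[\osc_E\omega^\nu\le Ce^{-c/\sqrt\nu}\]
for every connected component $E$ of $\{|\psi^\nu|>s\}$. Every sequence $\nu_k\to0$ has a subsequence along which $u^{\nu_k}$ converges uniformly in $\overline\Omega$ to a Prandtl--Batchelor flow with bounded vorticity. In each eddy of the limit, the vorticities converge locally uniformly.
\end{Theorem}

\begin{proof}
Lemma \ref{navierbound} provides (\ref{M}), so the estimate is Proposition \ref{homog}. The same lemma bounds $u^\nu$ in $W^{1,4}$ and $\omega^\nu$ in $L^\infty$. This gives a uniformly convergent subsequence whose limit has bounded vorticity. For divergence free $\varphi\in C_c^\infty(\Omega)$ we have
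\begin{equation}\label{weak}
\int_\Omega u^\nu\cdot(u^\nu\cdot\nabla)\varphi\,dx=-\nu\int_\Omega u^\nu\cdot\Delta\varphi\,dx,
\end{equation}
so the limit satisfies condition (i) of Definition \ref{PB}. The remaining assertions follow from Lemma \ref{limit}.
\end{proof}

In particular, no vortex sheet can form between two eddies. The next result determines the limits with a single eddy.

\begin{Theorem}\label{thmB}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] Some sequence of solutions of (\ref{NS}), (\ref{navier}), with $\nu_k\to0$, converges uniformly to a Prandtl--Batchelor flow whose only eddy is $\Omega$.
\item[(b)] $\int_{\bd}fq\,dS\ne0$.
\end{enumerate}
The limit in (a) is necessarily $\omega_*\nabla^\perp\phi$, with $\omega_*$ given by (\ref{star}). If (b) holds, there are solutions $u^\nu$ for all small $\nu$ such that $u^\nu\to\omega_*\nabla^\perp\phi$ in $W^{1,p}(\Omega)$ for every $p<\infty$.
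\end{Theorem}

\begin{proof}
Assume (a). The limit is $m\nabla^\perp\phi$ for some constant $m\ne0$. By Lemmas \ref{navierbound} and \ref{limit}, the vorticities are uniformly bounded and converge pointwise to $m$. Passing to the limit in (\ref{energy}), we find
\[m^2|\Omega|=m\int_{\bd}fq\,dS+m^2\int_{\bd}\beta q^2dS .\]
Thus $m=\omega_*$, and (b) holds.

Assume (b), and take the solutions given by Proposition \ref{exist}. Their vorticities converge to $\omega_*$ in $L^4$ and are bounded by Lemma \ref{navierbound}. They therefore converge in $L^p$ for every $p<\infty$. Elliptic regularity gives the convergence of $u^\nu$ in $W^{1,p}$, and (a) follows.
\end{proof}

{\bf Remark 1:} Suppose that $f>0$ and $0\le\beta q<1$ on $\bd$. Then every family of solutions converges to $\omega_*\nabla^\perp\phi$. Indeed, let $m=\min\omega^\nu$, which is attained on $\bd$. By comparison, $\psi^\nu\le m\phi$ and $\partial_\n\psi^\nu\ge mq$. At the minimum point, (\ref{navierv}) gives $m\ge f+\beta qm$, so $m\ge\min f$. Hence $\Omega$ is the only eddy of any limit, and Theorem \ref{thmB} applies. In the unit disk, the condition on $\beta q$ reads $0<\alpha\le2$.

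{\bf Remark 2:} In the unit disk, with constant $\alpha$ and $f=\alpha U$, formula (\ref{star}) says that $\omega_*$ is twice the mean of $U$, whatever the value of $\alpha$. The no-slip formula of \cite{batchelor,wood} has the root mean square of $U$ in place of the mean.

\smallskip
Finally, we treat the no-slip condition.

\begin{Theorem}\label{thmC}
Let $u^k$ be solutions of (\ref{NS}), (\ref{noslip}) with viscosities $\nu_k\to0$. Assume that none of the stream functions $\psi^k$ changes sign. For each $s>0$ there are $C,c>0$, depending only on $s$, $\Omega$ and $\|U\|_{L^3}$, such that
\[\osc_E\omega^k\le Ce^{-c/\sqrt{\nu_k}}\]
for every connected component $E$ of $\{|\psi^k|>s\}$. A subsequence of $u^k$ converges strongly in $L^4(\Omega)$ to a Prandtl--Batchelor flow. In each eddy of the limit, the velocities and vorticities converge locally uniformly.
\end{Theorem}

\begin{proof}
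Lemma \ref{noslipbound} provides (\ref{M}), so the estimate is Proposition \ref{homog}. Along a subsequence, $\psi^k\to\psi$ uniformly and $u^k\rightharpoonup u=\nabla^\perp\psi$ in $L^4$, and Lemma \ref{limit} applies.

Fix $s>0$. On the compact set $\{|\psi|\ge s\}$ we have $u^k\to u$ uniformly. For large $k$, the set $\{|\psi|<s\}$ is contained in $\{|\psi^k|<2s\}$. So (\ref{layer}) gives
\[\int_{\{|\psi|<s\}}|u^k|^4dx\le2s\int_{\bd}|U|^3dS,\]
and the weak limit $u$ obeys the same bound. Since $s$ is arbitrary, $u^k\to u$ strongly in $L^4$. We may now pass to the limit in (\ref{weak}) to obtain condition (i) of Definition \ref{PB}.
\end{proof}

Three questions remain open. The first is whether no-slip flows with counter-rotating eddies are bounded in $L^4$ uniformly in viscosity. If they are, Proposition \ref{homog} and Lemma \ref{limit} apply to them unchanged. The proof of Lemma \ref{noslipbound} fails for such flows because the weight $h(\psi)$ in (\ref{cubic}) changes sign. The second is which arrangements of several eddies actually occur. Theorems \ref{thmA} and \ref{thmC} allow any number of eddies, as well as regions at rest, while Theorem \ref{thmB} constructs only the single eddy. The third is the value of the vorticity selected under the no-slip condition, for which we have no analogue of (\ref{star}).

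\end{document}
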